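\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}

\newcommand\cA{\mathcal{A}}\newcommand\cE{\mathcal{E}}\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}\newcommand\cO{\mathcal{O}}\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}\newcommand\cV{\mathcal{V}}\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}\newcommand\cY{\mathcal{Y}}\newcommand\cZ{\mathcal{Z}}
\newcommand\fD{\mathfrak{D}}\newcommand\fm{\mathfrak{m}}
\newcommand\bA{\mathbb{A}}\newcommand\GG{\mathbb{G}}\newcommand\PP{\mathbb{P}}\newcommand\ZZ{\mathbb{Z}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Sym}{\operatorname{Sym}}
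\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\ST}{\overline{\mathrm{ST}}}
\newcommand{\aff}{\mathrm{aff}}\newcommand{\red}{\mathrm{red}}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\hat}{\widehat}\renewcommand{\bar}{\overline}

\begin{document}

\title{Existence of good moduli spaces for higher Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for an Artin $n$-stack of finite type over an algebraically closed field of characteristic $0$ to admit a good moduli space. Nothing is assumed about $n$, the diagonal, or the homotopy groups. Apart from linear reductivity at closed points, the condition is topological. We deduce that the existence parts of $\Theta$-completeness and S-completeness give a separated good moduli space for every such stack, and we show that the converse fails in this generality.
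\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which Artin $n$-stacks of finite type over an algebraically closed field $k$ of characteristic $0$ admit a good moduli space.

For $n=1$, Alper and Smyth \cite[Theorem B]{AS} proved the following sufficient criterion. A good moduli space exists if each closed point $x$ has an affine \'etale neighborhood $[\Spec A/G_x]\to\cX$, with $G_x$ reductive, which (1a) preserves stabilizers at closed points and (1b) maps closed points to closed points, and if (2) the closure of each $k$-point has a good moduli space. Alper, Hall and Rydh \cite{AHR} constructed quotient neighborhoods for stacks with affine stabilizers, and found a necessary and sufficient form of the criterion when the diagonal is affine. Alper, Halpern-Leistner and Heinloth \cite[Theorem A]{AHLH} proved that a $1$-stack with affine stabilizers and separated diagonal has a separated good moduli space if and only if it is $\Theta$-complete and S-complete. They treat non-separated moduli spaces in \cite[Theorem 4.1]{AHLH}. The theory was carried over to derived $1$-stacks in \cite{AHPS}, where higher stacks are left for future work.

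All of these results rest on \'etale quotient presentations. These do not exist at a point with a higher homotopy group of positive dimension, such as a complex with a negative self-extension in the moduli stack of \cite{TV}. Nor do they exist in the presence of non-affine stabilizers. Truncating does not help, because the $1$-truncation of an Artin $n$-stack need not be algebraic (Example \ref{ex-complexes}).

To state our first result, let $R$ be a discrete valuation ring over $k$ with uniformizer $\varpi$ and fraction field $K$. Following \cite{AHLH}, put
$$\Theta_R=[\Spec R[t]/\GG_m],\qquad \ST_R=[\Spec \big(R[s,t]/(st-\varpi)\big)/\GG_m],$$
where $s$ and $t$ have weights $1$ and $-1$. Each has a unique closed point $0$. A morphism $\ST_R\setminus 0\to\cX$ is the same as a \emph{gluing} $(\xi,\xi',\alpha)$, consisting of $\xi,\xi'\in\cX(R)$ and an isomorphism $\alpha:\xi_K\cong\xi'_K$. We say that a gluing, or a morphism $\Theta_R\setminus 0\to\cX$, \emph{can be filled} if it extends over $0$ after an extension of discrete valuation rings. No uniqueness is required. In Section 3 we prove:

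\begin{thmA}
Let $\cX$ be an Artin $n$-stack of finite type over $k$. Suppose that every morphism $\Theta_R\setminus 0\to\cX$ can be filled.
\begin{enumerate}
\item If every gluing can be filled, then $\cX$ admits a separated good moduli space.
\item If a gluing $(\xi,\xi',\alpha)$ can be filled whenever $\xi'=\xi$ or $\xi'$ is defined over a subfield of $R$, then $\cX$ admits a good moduli space.
\end{enumerate}
\end{thmA}

The converse is false in this generality: in Example \ref{ex-jacobian} there is a proper good moduli space, and a morphism from $\Theta_R\setminus 0$ which cannot be filled. The exact condition is of a different kind. Call $R$ a \emph{test ring} if it is the local ring of a smooth $k$-curve at a closed point.

\begin{defn}
Let $R$ be a test ring. A \emph{normalized orbit} of $\cX$ over $R$ is a finite morphism $\cZ\to\cX_R$ such that $\cZ$ is normal and has a dense $K$-rational point. A \emph{limit} of $\cZ$ is a closed point of its special fiber. Morphisms of normalized orbits are morphisms over $\cX_R$.
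\end{defn}

Our main result, from which Theorem A is deduced, is proved in Section 2:

\begin{thmB}
An Artin $n$-stack $\cX$ of finite type over $k$ admits a good moduli space if and only if:
\begin{enumerate}
\item Every closed point of $\cX$ has linearly reductive stabilizer.
\item Every morphism of normalized orbits of $\cX$ is bijective on limits.
\end{enumerate}
The good moduli space is separated (resp.\ proper) if and only if every normalized orbit has at most one (resp.\ exactly one) limit.
\end{thmB}

In particular, $\cX$ has a proper good moduli space if and only if (1) holds and every normalized orbit has exactly one limit. The last condition may be viewed as a refinement of the weak properness of \cite{ASW}.

We use Alper's definition of a good moduli space, which asks for exactness on quasi-coherent sheaves. For general stacks this is weaker than the vanishing of higher direct images required in \cite{AHPS}. We do not treat positive characteristic, and we do not know to what extent Theorem A has a converse for higher stacks with affine stabilizers.

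\subsection*{Sketch of proof}
As in \cite{AS}, we construct \'etale neighborhoods with good moduli spaces and then glue. Let $x$ be a closed point of a reduced stack $\cX$, and suppose that its stabilizer is connected, with reductive affinization $H$. We cannot map a quotient $\cW=[\Spec A/H]$ to $\cX$ by an \'etale morphism. Instead we find one which shares a smooth chart with $\cX$:
\begin{equation}\label{diagram-roof}
\vcenter{\xymatrix@R=14pt{
 & V\ar[dl]\ar[dr] & & \\
\cW\ar[dr] & & \cY\ar[dl]\ar[r]^{\text{\'etale}} & \cX\\
 & \Spec A^H & &
}}
\end{equation}
Both arrows out of $V$ are smooth with connected fibers. The action of $H$ exists on a formal slice at $x$. We algebraize it together with finitely many coherent sheaves on $\cX$, chosen to separate the points of $\cX$ and the components of their stabilizers. This forces every constructible sheaf on $\cY$ to descend from $V$ to $\cW$, so that $\cY$ inherits the topological properties of a GIT quotient. Applying the same construction to the total space of a coherent sheaf then shows that $\Gamma(\cY,-)$ is exact. The argument makes no use of Tannaka duality, which already fails for $1$-stacks with non-affine stabilizers \cite[\S10]{HR}.

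Condition (2) of Theorem B controls the gluing. Injectivity on limits yields (1a), and surjectivity yields (1b) and a weak form of (2) of \cite{AS}. Our neighborhoods need not be affine, or even separated, over $\cX$, so it is not automatic that their fiber products have good moduli spaces. We prove this by viewing them as constructible sheaves.

\subsection*{Notation}
A \emph{stack} is an Artin $n$-stack, for some $n$, which is strongly of finite presentation \cite[\S2.1]{Toen} over $k$ or over the noetherian $k$-algebra indicated. This is what finite type means above. For $n=1$ these are the quasi-separated algebraic stacks of finite type. Stacks and sheaves are not derived.

\emph{\'Etale} morphisms are understood to be representable by algebraic spaces and of finite presentation, but not necessarily separated. Thus an \'etale $\cX$-stack is the same as a constructible sheaf of sets on $\cX$. Quasi-coherent sheaves and representable morphisms satisfy smooth descent, so constructions which commute with smooth base change, such as reduction, normalization and pushforward, are available for all $n$. As for $n=1$, a quasi-coherent sheaf is the union of its coherent subsheaves, and $\Gamma$ commutes with filtered colimits and flat base change.

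\begin{defn}
A \emph{good moduli space} is a morphism $\cX\to M$ to a quasi-separated algebraic space of finite type such that, for every affine $M'$ \'etale over $M$, the functor $\Gamma(\cX_{M'},-)$ is exact on quasi-coherent sheaves and $\Gamma(\cX_{M'},\cO)=\Gamma(M',\cO)$. For $n=1$ this is the notion of \cite{Alper}, where finite type is automatic.
\end{defn}

\begin{defn}
The \emph{stabilizer} of a field-valued point $x$ is the algebraic group $G_x=\pi_1(\cX,x)$. A morphism $f$ is \emph{stabilizer preserving} at $x$ if $G_x\to G_{f(x)}$ is an isomorphism. An algebraic group $G$ is \emph{linearly reductive} if its representations are semisimple, or equivalently if $G_\aff=\Spec\Gamma(G,\cO)$ is reductive.
\end{defn}

\section{Proof of Theorem B}

\subsection*{General facts}
We use three standard tools.

\emph{Gerbes.} By \cite[Corollaries 2.8 and 2.9]{Toen}, a stack $\cX$ has a finite descending chain of closed subsets whose successive differences $\cX_1,\cX_2,\dots$, with their reduced structures, are gerbes over algebraic spaces $M_i$ along which $\pi_1$ is a flat group algebraic space of finite type. By generic smoothness we may take $M_i$ smooth and affine and $\cX_i\to M_i$ smooth. In particular, a $k$-point $y$ defines a reduced locally closed substack $\cG_y$. Its $1$-truncation is $BG_y$, and $\Spec k\to\cG_y$ is smooth and surjective. Quasi-coherent sheaves on $\cG_y$ are representations of $G_y$. The fiber $\cE_y$ of an \'etale morphism $\cE\to\cX$ is a finite set with an action of $G_y/G_y^\circ$, and the isotropy group in $G_y$ of $e\in\cE_y$ is $G_e$.

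\emph{Connected components.} A smooth morphism $\cV\to\cX$ factors as $\cV\to\pi_0(\cV/\cX)\to\cX$, where the first arrow is smooth and surjective with geometrically connected fibers and the second is \'etale. This commutes with base change. For $1$-stacks over a scheme it is \cite[Th\'eor\`eme 2.5.2]{Romagny}. In general one works over an atlas of $\cX$ and takes the coequalizer of the $\pi_0$'s of an atlas $V$ of $\cV$ and an atlas of $V\times_\cV V$.

Suppose that $\cV\to\cX$ is smooth and surjective with connected fibers. Then pullback is fully faithful on \'etale $\cX$-stacks. An \'etale $\cV$-stack $\cE$ which is constant on the fibers over $k$-points is the pullback of $\pi_0(\cE/\cX)$. If $\cV$ is reduced, then so is $\cV\times_\cX\cV$, and a function on $\cV$ which is constant on these fibers descends to $\cX$.

\emph{Normalization.} For a test ring $R$ and $\xi\in\cX(K)$, let $\cZ_\xi$ be the normalization of $\cX_R$ in $\xi:\Spec K\to\cX_R$. Equivalently, it is the normalization of the closure of $\xi$ in the finite \'etale cover $\pi_0(\Spec K/\cG_\xi)$ of $\cG_\xi\subseteq\cX_K$. It is a normalized orbit. Its dense point is the only point over $\xi$, and has stabilizer $G_\xi^\circ$. A lift of $\xi$ to a finite $\cX_R$-stack extends uniquely to $\cZ_\xi$; in particular, automorphisms of $\xi$ act on $\cZ_\xi$ over $\cX_R$. If $\cW\to\cX$ is \'etale, then $\cW\times_\cX\cZ_\xi$ is the normalization of $\cW_R$ in the finite $K$-scheme $\cW\times_\cX\Spec K$. In the same way, a $k$-point $y$ gives a finite morphism $\cZ_y\to\cX$.

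The next lemma is part of \cite[Proposition 4.7 and Theorem 4.16]{Alper} for $n=1$, and the proof is the same for all $n$.

\begin{lem}\label{lem-basic}
Suppose that $\Gamma(\cX,-)$ is exact, and let $B=\Gamma(\cX,\cO)$.
\begin{enumerate}
\item[(a)] $\Gamma$ is exact on every stack affine over $\cX$, and $\Gamma(\cX\otimes_BB',\cO)=B'$ for every $B$-algebra $B'$.
\item[(b)] $\Gamma(\cX,F)$ is a finite $B$-module for every coherent sheaf $F$.
\item[(c)] $\cX\to\Spec B$ is surjective and closed, and is bijective on closed points.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), the first claim is clear and the second follows from a free presentation of the module $B'$. For (b), finitely many global sections generate the same subsheaf $F'\subseteq F$ as all of them, and we apply $\Gamma$ to $\cO^r\twoheadrightarrow F'$. Surjectivity follows from (a). A closed substack with ideal $I$ has ring of functions $B/\Gamma(I)$, so its image is closed. If $I+J=\cO$ then $\Gamma(I)+\Gamma(J)=B$, so disjoint closed substacks have disjoint images. This gives (c).
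\end{proof}

\begin{lem}\label{lem-hensel}
Let $\pi:\cX\to M$ be a good moduli space, $x\in\cX$ a closed point and $\cE\to\cX$ an \'etale morphism. Then the stalk of the \'etale sheaf $\pi_*\cE$ at $\pi(x)$ is $(\cE_x)^{G_x}$.
\end{lem}

\begin{proof}
We follow the proof of proper base change in degree zero \cite[XII]{SGA4}. Replace $M$ by its henselization at $\pi(x)$, so that $x$ is the only closed point of $\cX$. We must show that sections of $\cE$ over $\cG_x$ extend uniquely to $\cX$. Uniqueness holds because two sections agree on an open substack.

Before henselizing, choose a stratification by smooth stacks $\cX_i$ and finite \'etale covers $\cX_i'\to\cX_i$ over which $\cE$ is constant, with fiber $F_i$. Let $p_i:\cZ_i\to\cX$ be the normalization of $\cX$ in $\cX_i'$. Since $\cZ_i$ is normal, the constant sheaf $F_i$ on $\cX'_i$ pushes forward to the constant sheaf on $\cZ_i$. We obtain an injection $\cE\to\prod_ip_{i*}F_i$. Its image is open, so a section of the product which lies in $\cE$ at $x$ lies in $\cE$. It thus suffices to extend locally constant functions from $p_i^{-1}(x)$ to $\cZ_i$. The ring $\Gamma(\cZ_i,\cO)$ is finite over a henselian local ring, so it is a product of local rings. By Lemma \ref{lem-basic}(c), the factors correspond to the closed points of $\cZ_i$, which are the points of $p_i^{-1}(x)$.
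\end{proof}

\begin{lem}\label{lem-universal}
A good moduli space $\pi:\cX\to M$ is initial among morphisms from $\cX$ to quasi-separated algebraic spaces of finite type.
\end{lem}

\begin{proof}
Let $g:\cX\to T$ be such a morphism and $T'\to T$ an \'etale cover with $T'$ affine. Stabilizers act trivially on the fibers of $g^*T'$. By Lemma \ref{lem-hensel}, $g$ lifts to $g':\cX\to T'$ \'etale locally on $M$, and $g'$ factors uniquely through $M$. The same lemma shows that $\pi_*\pi^*$ is the identity on \'etale $M$-spaces. Hence every factorization of $g$ through $M$ lifts to a factorization of $g'$. The local factorizations of $g$ are therefore unique, and they glue.
\end{proof}

\subsection*{A substitute for \'etale GIT presentations}
By a \emph{datum} we mean a finite collection of coherent modules and coherent algebras, together with finitely many global sections of them. A datum on a $k$-scheme is \emph{constant} if it is isomorphic to the pullback of a datum on $\Spec k$.

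\begin{lem}\label{lem-datum}
Every stack $\cX$ over $k$ has a datum $\fD$ with the following property. Let $g:T\to\cX$ be a morphism from a smooth connected $k$-scheme such that $g^*\fD$ is constant. Then $g$ factors through $\cG_y$ for some $k$-point $y$, and $g^*\cE$ is constant for every \'etale $\cE\to\cX$.
\end{lem}

\begin{proof}
Stratify $\cX$ by gerbes $\cX_i\to M_i$ as above, with inclusions $j_i:\cX_i\to\cX$. We may assume that $\cX_i$ has a finite \'etale cover $\cX_i'$ with connected stabilizers. Indeed, after shrinking $M_i$ there is an \'etale cover $M_i'\to M_i$ which lifts to a smooth morphism $M_i'\to\cX_i$, and $\pi_0(M_i'/\cX_i)$ is finite over a dense open substack.

Let $\fD$ consist of the following: the algebra $\cO_\cX$; the algebra $\cA_i$ of the normalization of $\cX$ in $\cX_i'$, for each $i$; and, for each $f$ in a finite set of generators of $\Gamma(M_i,\cO)$, the submodule $L_f\subseteq j_{i*}\cO_{\cX_i}$ generated by $1$ and $f$, with these two sections.

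The fiber of $\fD$ at a $k$-point $y$ determines $y$. Indeed, $y$ lies in $\cX_i$ for the largest $i$ with $\cA_i|_y\neq0$, and the ratio of the two sections of $L_f|_y$ is then $f(y)$. So $g$ factors through some $\cG_y\subseteq\cX_i$. Since $g^*\cA_i$ is constant, $g$ lifts to $\cX_i'$. It then factors through a residual gerbe with connected stabilizer, and every constructible sheaf is constant on such a gerbe.
\end{proof}

Let $x\in\cX$ be a closed point and $\cI$ the ideal of $\cG_x$. A \emph{slice} at $x$ is a smooth morphism $U\to\cX$ from an affine scheme such that $U\times_\cX\cG_x$ is a single reduced point $u$. To find one, cut an atlas $U'$ by functions which restrict to a regular system of parameters of $U'\times_\cX\cG_x$ at a point, and shrink. The result is smooth over $\cX$ because the fiber $U'\times_\cX\Spec k$ is smooth over $U'\times_\cX\cG_x$.

In the next two lemmas we fix a slice and a datum $\fD$ containing the algebra $\cO_\cX$. We assume that $G_x$ is linearly reductive and put $H=(G_x)_\aff$. We write $\hat\cO$ for the completed local ring of $U$ at $u$ and $\fm=\cI\hat\cO$ for its maximal ideal. The first lemma adapts an argument of Rim \cite{Rim}.

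\begin{lem}\label{lem-formal}
The group $H$ acts on $\hat\cO$, and the pullback $\hat\fD$ of $\fD$ to $\hat\cO$ has an $H$-equivariant structure. These actions are algebraic modulo each power of $\fm$, and the action on $\fm/\fm^2=(\cI/\cI^2)|_x$ is the natural one.
\end{lem}

\begin{proof}
Let $U_r=\Spec\hat\cO/\fm^{r+1}$. An endomorphism of $U_r$ over $\cX$ acts on $\fm/\fm^2$ through an element of $G_x(k)$, so it is invertible. Let $\Lambda_r$ be the group of homotopy classes of these automorphisms. Then $\Lambda_0=G_x(k)$, and $\Lambda_{r+1}\to\Lambda_r$ is surjective because $U\to\cX$ is smooth.

Let $F_r$ be the direct sum of the pullbacks to $U_r$ of the members of $\fD$. The group $\Lambda_r$ acts on this finite-dimensional vector space. It respects the summands, the module and algebra structures, the sections and the $\fm$-adic filtration, and it acts on the associated graded space through $H$. These are closed conditions, so they also hold for the Zariski closure $H_r$ of the image of $\Lambda_r$ in $H\times\GL(F_r)$. The maps $H_{r+1}\to H_r\to H$ are therefore surjective with unipotent kernels. By the Levi decomposition we can choose compatible splittings $H\to H_r$ inductively.
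\end{proof}

\begin{lem}\label{lem-algebraize}
There are an affine $H$-scheme $\Spec A$ of finite type over $k$ with a fixed point $w$, a pointed affine scheme $(V,v)$, and \'etale morphisms
$$(\Spec A,w)\longleftarrow(V,v)\longrightarrow(U,u),$$
such that $T_w\Spec A\cong T_uU$ is $H$-equivariant and $\fD|_V$ is pulled back from $[\Spec A/H]$.
\end{lem}

\begin{proof}
We apply the approximation theorem twice, in the following form \cite{Popescu}. If $Q$ is an excellent henselian local ring and $\Psi$ is a functor from $Q$-algebras to sets which commutes with filtered colimits, then every element of $\Psi(\hat Q)$ agrees modulo $\fm_Q^2$ with an element of $\Psi(Q)$.

Let $N=T_uU$, $P=k[N]$ and $D=P^H$, and let $\hat P$ and $\hat D$ be the completions at the origin. For a $D$-algebra $C$ write $P_C=P\otimes_DC$. After shrinking $U$, embed it as a closed subscheme of an affine \'etale neighborhood $N'$ of $0\in N$, inducing the identity on tangent spaces. We regard $\fD|_U$ as a datum on $N'$. Lemma \ref{lem-formal} gives an equivariant surjection $\hat P\to\hat\cO$ which is also the identity on tangent spaces. The two surjections $\hat P\to\hat\cO$ differ by an automorphism of $\hat P$. So there is a morphism $\varphi:\Spec\hat P\to N'$, tangent to the identity, such that $\varphi^*\fD$ is equivariant.

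By \cite[Theorem 1.3]{AHR}, finite equivariant $P_{\hat D}$-modules are equivalent to compatible systems of finite equivariant modules on the infinitesimal neighborhoods of the origin. Hence $\varphi^*\fD$ is the completion of an equivariant datum $\fD'$ over $P_{\hat D}$. The henselization of $P_{\hat D}$ at the origin is excellent, with completion $\hat P$. Approximating $\varphi$ and the isomorphism $\varphi^*\fD\cong\fD'\otimes\hat P$ over this ring, we obtain the following objects for $C=\hat D$:
\begin{itemize}
\item an equivariant datum $\fD'$ over $P_C$;
\item an \'etale morphism $V'\to\Spec P_C$ with $V'$ affine;
\item a morphism $\varphi:V'\to N'$ and an isomorphism $\varphi^*\fD\cong\fD'|_{V'}$.
\end{itemize}
Moreover, $V'$ has a point $v$ over the origin with $\varphi(v)=u$ and $d\varphi_v=\mathrm{id}$.

Isomorphism classes of such objects, with $\fD'$ finitely presented, form a functor of $C$ which commutes with filtered colimits. The existence of $v$ depends only on the reduction modulo $\fm_D^2$. Approximating over the henselization of $D$, we obtain the same objects for an \'etale $D$-algebra $C$. Now $V'$ is \'etale over $N$, so $\varphi$ is \'etale at $v$, and we shrink $V'$ to make it \'etale. Let $A$ be the image of $P_C$ in the algebra of $\fD'$ corresponding to $\cO_\cX$. By flatness, $V'\times_{\Spec P_C}\Spec A=\varphi^{-1}(U)$. We take this scheme for $V$.
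\end{proof}

The approximation has changed the action of $H$, and the new action is related to $\cX$ only through $\fD$ and the tangent space. The next proposition shows that this is enough.

\begin{prop}\label{prop-model}
Let $\cX$ be a reduced stack over $k$, and $x$ a closed point with linearly reductive stabilizer. There are an \'etale morphism $\cY\to\cX$ and a point $y\in\cY_x$ with stabilizer $G_x^\circ$ such that $B=\Gamma(\cY,\cO)$ is finitely generated, and $\pi:\cY\to S=\Spec B$ has the following properties.
\begin{enumerate}
\item[(a)] $\pi$ is closed, and the fiber over each $s\in S(k)$ has a unique closed point $y_s$.
\item[(b)] If $\cE\to\cY$ is \'etale and $G_{y_s}$ fixes a point of $\cE_{y_s}$, then $\cE$ has a section over $\cY\times_SS'$ for some \'etale neighborhood $S'$ of $s$.
\item[(c)] Every $G_x^\circ$-invariant vector of $(\cI/\cI^2)|_x$ is the class of a function in $B$ vanishing at $y$.
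\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be a slice. Replacing $\cX$ by $\pi_0(U/\cX)$, we may assume that $G_x$ is connected. Apply Lemma \ref{lem-algebraize} to the datum of Lemma \ref{lem-datum}, and put $\cW=[\Spec A/H]$. We call the smooth subschemes $V\times_\cX\cG_z\subseteq V$, for $z\in\cX(k)$, the \emph{leaves}. The datum $\fD$ is constant on the fibers of $V\to\cW$, so each connected component of such a fiber maps into a leaf.

\emph{Step 1: after shrinking $V$, the functions in $A^H$ are locally constant on leaves.} Let $Q\to V\times_\cX V$ be a smooth atlas, with projections $p_1,p_2:Q\to V$. Replacing $V$ by an affine \'etale neighborhood of $v$, we may assume that the diagonal lifts to $e:V\to Q$. Applying $dp_2$ to generators of $e^*\ker(dp_1)$, we get vector fields $\partial_1,\dots,\partial_l$ on $V$. For $a\in V(k)$, the morphism $p_2$ from $p_1^{-1}(a)$ to the leaf through $a$ is smooth. So the $\partial_i(a)$ span the tangent space of that leaf.

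Let $\cX^{[r]}\subseteq\cX$ be defined by $\cI^{r+1}$, and put $\hat B=\varprojlim\Gamma(\cX^{[r]},\cO)\subseteq\hat\cO$. If $f\in\hat B$, then $p_1^*f=p_2^*f$ in the completion of $Q$ at $e(v)$, so $\partial_if=0$ for all $i$. Let $\theta$ be a vector field on $V$ coming from the action of the Lie algebra of $H$ on $A$. It is tangent to the leaves. Since $V$ is reduced, $g\theta$ is a linear combination of the $\partial_i$ for some nonzerodivisor $g$. As $g$ remains a nonzerodivisor in $\hat\cO$, we get $\theta f=0$. Since $H$ is connected, this shows that $\hat B\subseteq\hat\cO^H$, where $H$ now acts through $\hat\cO=\hat A_w$.

This action induces the natural one on $\fm/\fm^2$, and hence on each $\fm^r/\fm^{r+1}$. Therefore
$$(\fm^r/\fm^{r+1})^H=\Gamma(\cG_x,\cI^r/\cI^{r+1}).$$
By linear reductivity and d\'evissage, $\Ext^1(\cO,F)=0$ for every coherent sheaf $F$ supported at $x$. So every element of the displayed space lifts to $\hat B$. Successive approximation gives $\hat B=\hat\cO^H$. Thus the $\partial_i$ annihilate the image of $A^H$ in $\hat\cO$. As $A^H$ is finitely generated, they annihilate $A^H$ on a neighborhood of $v$. This proves the claim, which persists when $A^H$ is replaced by an \'etale algebra over it.

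\emph{Step 2: construction of $\cY$.} Shrink $V$ so that $v$ is the only point over $w$. The fiber of $V\to\cW$ over $w$ is then $H$, so $\pi_0(V/\cW)_w$ is a single point. By Lemma \ref{lem-hensel}, after base change to an affine \'etale neighborhood in $\Spec A^H$, the morphism $\pi_0(V/\cW)\to\cW$ has a section. Replace $V$ by the preimage of this open substack. Now $V\to\cW$ is smooth and surjective with connected fibers.

Put $\cY=\pi_0(V/\cX)$ and let $y$ be the image of $v$. Each fiber of $V\to\cW$ over a $k$-point maps to a single point of $\cY$, so functions on $\cY$ descend from $V$ to $\cW$. By Step 1, functions on $\cW$ descend from $V$ to $\cY$. Hence $B=A^H$, and we have Diagram \eqref{diagram-roof}. Property (c) holds because $H$ is reductive.

\emph{Step 3: proof of {\upshape(a)} and {\upshape(b)}.} The preimage in $V$ of a closed subset of $\cY$ is also the preimage of a closed subset of $\cW$. So $\pi$ is closed. Moreover, every nonempty closed subset of $\pi^{-1}(s)$ contains the point $y_s$ determined by the closed point $w_s$ of $\cW$ over $s$. This proves (a).

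Let $\cE\to\cY$ be \'etale, and let $T$ be a fiber of $V\to\cW$ over a $k$-point. By Lemma \ref{lem-datum}, $\cE\times_\cX T$ and $\cY\times_\cX T$ are constant, and hence so is $\cE\times_\cY T$. Thus $\cE|_V\cong\cE'|_V$ for an \'etale $\cE'\to\cW$. A section of $\cE$ over $\cG_{y_s}$ gives a section over $V\times_\cW\cG_{w_s}$, which descends to a section of $\cE'$ over $\cG_{w_s}$. By Lemma \ref{lem-hensel} this extends to some $\cW\times_SS'$. Its pullback to $V\times_SS'$ descends to $\cY\times_SS'$.
\end{proof}

\subsection*{Local existence}
We call a coherent sheaf on a reduced stack \emph{torsion-free} if it has no nonzero subsheaf with nowhere dense support.

\begin{lem}\label{lem-split}
Let $\cZ$ be a reduced stack over $k$, and $z$ a closed point with linearly reductive stabilizer. Let $E\to\cO_\cZ$ be a surjection with $E$ coherent and torsion-free. Then it splits over some \'etale $\cZ'\to\cZ$ such that $G_z$ fixes a point of $\cZ'_z$.
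\end{lem}

\begin{proof}
Let $\cT=(\Spec_\cZ\Sym E)_\red$. The nilradical of $\Sym E$ is graded with nowhere dense support, so it vanishes in degrees $0$ and $1$. Hence $\cT$ contains the square-zero thickening $\cT_1=\Spec_\cZ(\cO\oplus E)$ of the zero section, and $E|_z$ is a direct summand of the conormal space of $\cG_z$ in $\cT$.

Choose a $G_z$-invariant vector $e\in E|_z$ mapping to $1$. By Proposition \ref{prop-model}(c), it is the class of a function on an \'etale neighborhood $(\cY,y)$ of $z\in\cT$. Put $\cZ''=\cY\times_\cT\cZ$. \'Etale morphisms extend uniquely over thickenings, so $\cY\times_\cT\cT_1=\Spec_{\cZ''}(\cO\oplus E)$. Restricting our function, we get a section $\sigma$ of $E$ over $\cZ''$ with value $e$ at $y$. After shrinking $\cZ''$ and dividing by a unit, $\sigma$ maps to $1\in\cO_{\cZ''}$.

Let $d$ be the size of the orbit $G_z\cdot y\subseteq\cZ''_z$. Let $\cZ'$ be the $d$-th symmetric power of $\cZ''$ in the category of constructible sheaves on $\cZ$. The orbit defines a fixed point of $\cZ'_z$, and the splitting $\frac1d\sum_i\mathrm{pr}_i^*\sigma$ descends to $\cZ'$.
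\end{proof}

\begin{lem}\label{lem-open}
Let $G$ be a flat group algebraic space of finite type over an integral $k$-variety. If the geometric generic fiber is linearly reductive, then so are the fibers over the $k$-points of a dense open subset.
\end{lem}

\begin{proof}
We may replace the base by any variety dominating it, and $G$ by its identity component. By Rosenlicht's decomposition (see \cite{Brion}) and the Levi decomposition, the geometric generic fiber is a quotient of $N\times L$, where $L$ is reductive and $N$ is connected and commutative with $\Gamma(N,\cO)$ equal to the ground field. The group $N$ is an extension of an abelian variety $A$ by the product of a torus and a vector group $N_u$. For any commutative group of this shape, linear reductivity is equivalent to $\Hom(N,\GG_a)=0$, that is, to the injectivity of the linear map $N_u^\vee\to\Ext^1(A,\GG_a)=H^1(A,\cO)$. The decompositions and the injectivity all spread out.
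\end{proof}

\begin{thm}\label{thm-local}
Let $\cX$ be a stack over $k$, and $x$ a closed point with linearly reductive stabilizer. There is an \'etale morphism $(\cW,w)\to(\cX,x)$, stabilizer preserving at $w$, such that $\cW$ has an affine good moduli space.
\end{thm}

\begin{proof}
We may assume that $\cX$ is reduced. Indeed, a solution for $\cX_\red$ extends to an \'etale morphism $\cW\to\cX$, and $\Ext^1(\cO_\cW,-)=0$ by d\'evissage. The surjection $\Gamma(\cW,\cO)\to\Gamma(\cW_\red,\cO)$ has a finitely generated nilpotent kernel by Lemma \ref{lem-basic}(b), so $\Gamma(\cW,\cO)$ is of finite type.

Take $\pi:\cY\to S=\Spec B$ as in Proposition \ref{prop-model}, and put $s_0=\pi(y)$. The point $y$ is closed because it lies over $x$, so $y=y_{s_0}$.

\emph{Step 1: if $G_{y_s}$ is linearly reductive, then $\Gamma(\cY,-)\otimes_BB_s$ is exact.} It suffices to show that $\Ext^1(\cO_\cY,F)\otimes_BB_s=0$ for coherent $F$. By d\'evissage we may assume that $F$ is a torsion-free sheaf on a reduced closed substack $i:\cZ\to\cY$. By Proposition \ref{prop-model}(a) we may assume that $y_s\in\cZ$. An extension of $\cO_\cY$ by $F$ is induced by an extension $0\to F\to E\to\cO_\cZ\to0$ on $\cZ$. Choose $\cZ'$ as in Lemma \ref{lem-split}, and apply Proposition \ref{prop-model}(b) to the constructible sheaf $i_*\cZ'$. We find that the extension splits over $\cY\times_SS'$. By flat base change, its class is annihilated by an element of $B$ not vanishing at $s$.

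\emph{Step 2: after shrinking $S$ around $s_0$, $\pi$ is a good moduli space.} Let $\Sigma$ be the set of points $y_s$ whose stabilizer is not linearly reductive. By Step 1 it suffices to show that $s_0$ is not in the closure of $\pi(\Sigma)$. Suppose that it is. Then there is a reduced irreducible closed substack $\cT\subseteq\cY$ in which $\Sigma\cap\cT$ is dense and with $s_0\in\pi(\cT)$.

A closed subset of $\cT$ with image $\pi(\cT)$ contains $y_s$ for every $k$-point $s$ of $\pi(\cT)$, so it equals $\cT$. Hence the generic fiber of $\cT\to\pi(\cT)$ consists of the generic point of $\cT$ alone, and it is the residual gerbe there. This gerbe is affine over $\cY\otimes_BB_{s_0}$. By Step 1 for $s=s_0$, the functor $\Gamma$ is exact on it, and remains so over an algebraic closure of its residue field. So the geometric generic stabilizer of $\cT$ is linearly reductive. By Lemma \ref{lem-open}, this contradicts the density of $\Sigma\cap\cT$.

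\emph{Step 3: the group of components.} Let $\Phi=G_x/G_x^\circ$, let $S^h$ be the henselization of $S$ at $s_0$, and put $\cY^h=\cY\times_SS^h$. By Lemma \ref{lem-hensel}, $\Hom_\cX(\cY^h,\cE)=\cE_x$ for every \'etale $\cE\to\cX$. Since $\cY^h$ is a limit of \'etale $\cX$-stacks, the action of $\Phi$ on this functor comes from an action on $\cY^h$ over $\cX$. By construction, the $\Phi$-orbit of $y$ in the fiber over $x$ equals its $G_x$-orbit. The group $\Phi$ then also acts on $S^h=\Spec\Gamma(\cY^h,\cO)$.

The translates of $S^h\to S$ embed $S^h$ equivariantly as a closed subscheme of the henselization of $\prod_\Phi S$ at $(s_0,\dots,s_0)$. Equivariant affine \'etale neighborhoods of this fixed point are cofinal. So $S^h$ is the limit of an equivariant system of affine \'etale neighborhoods $S'$ of $s_0$. By finite presentation, the action on $\cY^h$ descends to $\cY'=\cY\times_SS'$ for one of them.

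Let $\cW$ be the quotient of $\cY'$ by $\Phi$ in the category of constructible sheaves on $\cX$. The image $w\in\cW_x$ of $y$ is fixed by $G_x$. For quasi-coherent $F$ we have $\Gamma(\cW,F)=\Gamma(\cY',F)^\Phi$, because $\Phi\times\cY'\to\cY'\times_\cW\cY'$ is \'etale and surjective. Hence $\cW\to S'/\Phi$ is a good moduli space.
\end{proof}

\subsection*{\'Etale descent}
The following proposition contains \cite[Theorem B]{AS}: if $\bar{\{y\}}$ has a good moduli space, then that of $\cZ_y$ is a point, so $\cZ_y$ has a unique closed point. Step 3 of the proof is the argument of \cite[Proposition 2.6]{AS}.

\begin{prop}\label{prop-glue}
Let $f:\cW\to\cX$ be a surjective \'etale morphism of stacks over $k$, and let $\pi:\cW\to S$ be a good moduli space with $S$ affine. Suppose that:
\begin{enumerate}
\item At every closed point $w\in\cW$, the morphism $f$ is stabilizer preserving and $f(w)$ is closed.
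\item For every $k$-point $y$ of $\cX$, the stack $\cZ_y$ has a unique closed point.
\end{enumerate}
Then $\cX$ admits a good moduli space.
\end{prop}

\begin{proof}
\emph{Step 1: $\cW\times_\cX\cZ_y$ is a finite disjoint union of copies of $\cZ_y$.} We use noetherian induction on $\bar{\{y\}}$. Let $\cZ'$ be a connected component. It is normal, hence irreducible. Since the dense point of $\cZ_y$ has connected stabilizer, $\cZ'\to\cZ_y$ has degree one there.

The stack $\cZ'$ is finite over $\cW$ and has a dense $k$-point, so by Lemma \ref{lem-basic} it has a unique closed point $z'$. By (1) and (2), $z'$ lies over the closed point $z$ of $\cZ_y$ and has the same stabilizer. Every point over $z$ is closed, so $\cZ'\to\cZ_y$ has degree one over $z$.

Now let $z_1$ be any $k$-point of $\cZ_y$ other than the dense one, with image $y_1\neq y$ in $\cX$. It gives a finite morphism $\cZ_{y_1}\to\cZ_y$, whose image contains $z$. By induction, $\cW\times_\cX\cZ_{y_1}$ is constant over $\cZ_{y_1}$, and so is its open and closed substack $\cZ'\times_{\cZ_y}\cZ_{y_1}$. Hence $\cZ'\to\cZ_y$ has the same degree over $z_1$ as over $z$. It is thus \'etale of degree one everywhere, and so an isomorphism.

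\emph{Step 2: the fiber product.} Regard $\cQ=\cW\times_\cX\cW$ as a constructible sheaf on $\cW$ by the first projection. We claim that $\pi^*\pi_*\cQ\to\cQ$ is an isomorphism. Let $w\in\cW$ be closed. All points of $\cW$ over $f(w)$ are closed, so by (1) the group $G_w$ acts trivially on $\cQ_w=\cW_{f(w)}$. The claim therefore holds at $w$ by Lemma \ref{lem-hensel}. Now let $w'$ be any $k$-point of $\cW$. The morphism $\cZ_{w'}\to\cX$ factors through $\cZ_{f(w')}$, and $\cZ_{w'}\to S$ factors through a $k$-point. So both sheaves become constant on $\cZ_{w'}$, by Step 1. The map between them is bijective at a closed point of $\cZ_{w'}$, hence also at $w'$.

Thus $\cQ=\cW\times_SQ$, where the algebraic space $Q$ represents $\pi_*\cQ$. It is \'etale over $S$, and it is quasi-compact and quasi-separated because $\cQ$ is and $\pi$ is surjective. In particular, $\cQ\to Q$ is a good moduli space. The same argument applies to the second projection, and by Lemma \ref{lem-universal} it produces the same space $Q$. We obtain a diagram
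$$\xymatrix{
\cQ\ar@<.5ex>[r]\ar@<-.5ex>[r]\ar[d] & \cW\ar[r]^f\ar[d]^\pi & \cX\\
Q\ar@<.5ex>[r]\ar@<-.5ex>[r] & S &
}$$
in which both squares are cartesian and both lower arrows are \'etale.

\emph{Step 3: the quotient.} The good moduli space of $\cQ\times_\cW\cQ$ is $Q\times_SQ$, so $Q\rightrightarrows S$ is a groupoid by Lemma \ref{lem-universal}. Let $w\in\cW$ be closed and $s=\pi(w)$. The $k$-points of $Q$ over $(s,s)$ correspond to closed points of $\cQ$, and these lie over $(w,w)$ because the squares are cartesian. The points of $\cQ$ over $(w,w)$ form the set $G_w\backslash G_{f(w)}/G_w$, which has one element. So the unramified morphism $Q\to S\times S$ is injective on $k$-points, and $Q$ is an \'etale equivalence relation.

Let $M=S/Q$. The morphism $\cW\to M$ descends to $\cX$. The induced morphism $\cW\to\cX\times_MS$ of \'etale $\cX$-stacks becomes the isomorphism $\cQ\cong\cW\times_SQ$ after pullback along $f$, so it is an isomorphism. By flat descent, $\cX\to M$ is a good moduli space.
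\end{proof}

\subsection*{General existence results}

\begin{prop}\label{prop-criterion}
Let $\cX$ be a stack over $k$ whose closed points have linearly reductive stabilizers. Suppose that for every test ring $R$, every $\xi\in\cX(K)$ and every limit $z$ of $\cZ_\xi$:
\begin{enumerate}
\item[(a)] $z$ is fixed by every automorphism of $\xi$.
\item[(b)] $z$ is a specialization of every $K$-point of $\cZ_\xi$ which is closed in $(\cZ_\xi)_{\bar K}$.
\end{enumerate}
Then $\cX$ admits a good moduli space.
\end{prop}

\begin{proof}
We verify the hypotheses of Proposition \ref{prop-glue}. If $\xi=y_K$ for a $k$-point $y$, then $\cZ_\xi=(\cZ_y)_R$. So (b) shows that any two closed points of $\cZ_y$ are equal.

Let $x$ be a closed point, and take $f:(\cW,w)\to(\cX,x)$ and $\pi:\cW\to S$ from Theorem \ref{thm-local}. Call a geometric point $\omega\in\cW(\Omega)$ \emph{bad} if it is closed in $\cW_\Omega$, and either $f$ is not stabilizer preserving at $\omega$ or $f(\omega)$ is not closed in $\cX_\Omega$. It suffices to show that there are no bad points over some neighborhood of $\pi(w)$, since finitely many of the resulting neighborhoods will cover $\cX$.

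The bad points form a constructible set. Indeed, if $U$ is an atlas of a stack, then the pairs of isomorphic points form a constructible subset of $U\times U$, and the locus in $U$ over which its fibers are closed is constructible \cite[9.5.4]{EGA}. Also, $f$ fails to be stabilizer preserving at $\omega$ exactly when $(\omega,\omega)$ lies in the image of the complement of the diagonal of $\cW\times_\cX\cW$.

So if the claim fails, there are a test ring $R$ and a point $\omega\in\cW(K)$, bad over $\bar K$, such that $\pi(\omega)$ extends to an $R$-point of $S$ centered at $\pi(w)$. Put $\xi=f(\omega)$ and $\cZ=\cZ_\xi$. After enlarging $R$, we may assume that every geometric component of $G_\xi$ contains the class of an automorphism of $\xi$ defined over $K$, and that $\cZ$ has a $K$-point $\eta$ which is closed in $\cZ_{\bar K}$.

The stack $\cZ_\omega$ is the connected component of $\cW\times_\cX\cZ$ corresponding to the point $\omega$ of $\cW\times_\cX\Spec K$. The ring $\Gamma(\cZ_\omega,\cO)$ is contained in $K$ and is finite over the image of $\Gamma(S_R,\cO)$, which is $R$. So it equals $R$. By Lemma \ref{lem-basic}, $\cZ_\omega$ has a unique closed point $z'$, which is in the special fiber and lies over $w$. Its image $z\in\cZ$ lies over $x$, so $z$ is a limit.

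Since $f$ is stabilizer preserving at $w$, the point $z'$ is the only point of $\cW\times_\cX\cZ$ over $(w,z)$. By (a), every automorphism of $\xi$ fixes $z'$. It therefore preserves the component $\cZ_\omega$, and so fixes the point $\omega$ of $\cW\times_\cX\Spec K$. Hence $f$ is stabilizer preserving at $\omega$.

By (b), $z$ is a specialization of $\eta$. As $\cZ_\omega\to\cZ$ is open, $\eta$ is in its image. But $\omega$ is closed in $\cW_K$, so the generic fiber of $\cZ_\omega$ is a single point, which maps to the dense point of $\cZ$. Thus $\eta$ is the dense point, and $\xi$ is closed in $\cX_{\bar K}$. We have shown that $\omega$ is not bad, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that (1) and (2) hold, and let $\xi\in\cX(K)$. Let $\cZ'$ be the normalization of the reduced closure of $\xi$ in $\cX_R$. Automorphisms of $\xi$ act on $\cZ_\xi$ over $\cZ'$. Since $\cZ_\xi\to\cZ'$ is injective on limits, condition (a) of Proposition \ref{prop-criterion} holds. If $\eta$ is a $K$-point of $\cZ_\xi$, the normalization of its closure is a normalized orbit. It surjects onto the limits of $\cZ_\xi$, which gives (b). So $\cX$ admits a good moduli space.

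Conversely, let $\cX\to M$ be a good moduli space. For a closed point $x$, the functor $\Gamma(\cG_x,-)$ is exact, which is (1). By Lemma \ref{lem-basic}, a normalized orbit $\cZ$ has a good moduli space $N$ finite over $M_R$, and the limits of $\cZ$ correspond to the $k$-points of the special fiber of $N$. The space $N$ is normal and flat over $R$. Its generic fiber is reduced with a dense rational point, so it is $\Spec K$. A morphism of normalized orbits thus induces a finite birational morphism $N'\to N$, which is an isomorphism. This proves (2).

If $M$ is separated, then $N\to\Spec R$ is an open immersion by Zariski's main theorem, and if $M$ is proper it is an isomorphism. For the converses we use the valuative criteria, for which test rings suffice. Given a $K$-point of $M$, we may enlarge $R$ and lift it to $\xi\in\cX(K)$. The good moduli space $N$ of $\cZ_\xi$ is the normalization of $M_R$ in the given point. Each extension of the point to $R$ lifts to a section of $N\to\Spec R$, and such a section is an open immersion. If $\cZ_\xi$ has at most one limit, any two sections therefore coincide. If $\cZ_\xi$ has a limit, an \'etale chart of $N$ at the corresponding point gives an extension over a larger test ring.
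\end{proof}

\section{Proof of Theorem A}

\subsection*{General facts}
We make two observations. First, let $\cZ\to\cX$ be affine, for instance a normalized orbit or one of its geometric fibers. A morphism from $\Theta_R\setminus0$ or $\ST_R\setminus0$ to $\cZ$ can be filled as soon as its composition with $\cZ\to\cX$ can be filled, because $0$ has codimension two in a regular stack.

Second, let $\cZ$ be a normalized orbit with dense point $\xi$, and let $z$ be a limit. After enlarging the test ring, there is an \emph{arc from $\xi$ to $z$}: a point $\zeta\in\cZ(R')$ with generic fiber isomorphic to $\xi$ and special fiber $z$. To find it, choose a curve in an atlas which passes through a point over $z$ and whose generic point lies over the open gerbe $\cG_\xi$. Then normalize, and use that two points of a gerbe over a field become isomorphic over a finite extension. The same applies to a stack with a dense rational point over an algebraically closed field.

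The use of $\ST_R$ in the next lemma goes back to \cite[\S3]{AHLH}.

\begin{lem}\label{lem-reductive}
If every gluing of the form $(\xi,\xi,\alpha)$ can be filled, then every closed point $x\in\cX$ has linearly reductive stabilizer.
\end{lem}

\begin{proof}
Let $H=(G_x)_\aff\subseteq\GL_m$, and suppose that its unipotent radical $H_u$ is nontrivial. Choose a test ring $R$ and $h\in H_u(K)\setminus H(R)$. After enlarging $R$, we may lift $h$ to an automorphism $\alpha$ of $x_K$ and fill $(x_R,x_R,\alpha)$. The filling factors through the closed substack $\cG_x$, so it gives an $H$-torsor on $\ST_R$.

The induced $H/H_u$-torsor is trivial away from $0$, hence trivial. So the cocharacter $\GG_m\to H$ at $0$ lands in $H_u$, and is trivial. The associated vector bundle of rank $m$ thus has an invariant basis at $0$. This basis lifts to a trivialization over $\ST_R$. It follows that the transition matrix $h$ lies in $\GL_m(R)$, and hence in $H(R)$, a contradiction.
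\end{proof}

\subsection*{Existence}

\begin{proof}[Proof of Theorem A]
We first prove (2). By Lemma \ref{lem-reductive}, it suffices to check (a) and (b) of Proposition \ref{prop-criterion}. Let $z$ be a limit of $\cZ=\cZ_\xi$, and let $\zeta\in\cZ(R')$ be an arc from $\xi$ to $z$.

For (a), let $\alpha$ be an automorphism of $\xi$. The generic fibers of $\zeta$ and $\alpha\circ\zeta$ both lie in the open gerbe of $\cZ$, so they are isomorphic after enlarging $R'$. The two arcs have the same image in $\cX(R')$, so the resulting gluing can be filled in $\cX$, and hence in $\cZ$. The image of $0$ is a specialization of both $z$ and $\alpha(z)$. As these points are closed, $\alpha(z)=z$.

For (b), let $\eta$ be a $K$-point which is closed in $\cZ_{\bar K}$. Choose an arc from $\xi$ to $\eta$ in $\cZ_{\bar K}$, over a discrete valuation ring containing $\bar K$, and glue it to the constant family $\xi$. By hypothesis this gluing can be filled. The special fiber of $\ST$ is the union of two copies of $\Theta_\kappa$, where $\kappa\supseteq\bar K$ is the residue field, and their open points map to $\xi$ and $\eta$. Since $\eta$ is closed, the point $0$ maps to $\eta$. So we have a morphism $\Theta_\kappa\to\cZ_K$ with $1\mapsto\xi$ and $0\mapsto\eta$.

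Spreading out and specializing, we obtain such a morphism over a finite extension of $K$. We may assume that this extension is contained in the fraction field of $R'$. Together with $\zeta$, it defines $\Theta_{R'}\setminus0\to\cZ$, which can be filled. The image of $0$ is a specialization of both $z$ and $\eta$. It equals $z$ because $z$ is closed. This proves (b), and hence (2).

For (1), let $z$ and $z'$ be limits of a normalized orbit. Choose arcs from the dense point to $z$ and to $z'$ over a common test ring, glue them, and fill. The image of $0$ is a specialization of both points, so $z=z'$. By Theorem B, the good moduli space is separated.
\end{proof}

\appendix
\section{}

The examples below illustrate condition (2) of Theorem B, and show that it can neither be replaced by the hypotheses of Theorem A nor be reduced to the case $n=1$ by truncation.

\subsection*{Failure of condition (2)}

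\begin{example}
We revisit three examples from \cite[Appendix A]{AS}.

Let $X$ be the line with doubled origin and $\cX=[X/(\ZZ/2)]$, where the group exchanges the origins and fixes all other points. For $\xi=\varpi$, the normalized orbit $\cZ_\xi$ has two limits, and both map to the single limit of the closure of $\xi$. Here injectivity fails.

Let $\cX=[(\bA^2\setminus0)/\GG_m]$ with weights $(0,1)$. The closure of $(\varpi,1)$ has one limit, and it contains the closure of $(\varpi,0)$, which has none. Here surjectivity fails.

Let $\cX$ be the quotient of the nodal cubic by $\GG_m$. The closure of the open point has a unique closed point, but the normalized orbit $[\PP^1/\GG_m]_R$ has two limits, and it contains a copy of $(B\GG_m)_R$, which has one. So it is essential to normalize.
\end{example}

\subsection*{Failure of the converse of Theorem A}

\begin{example}\label{ex-jacobian}
Let $(E,o)$ be an elliptic curve. Let $J\to E$ be the smooth commutative group scheme whose fiber $J_p$ is the generalized Jacobian of $E$ with modulus $o+p$. It is the Jacobian of a family of nodal curves of genus two degenerating to a cuspidal curve. For $p\neq o$, the group $J_p$ is an extension of $E$ by $\GG_m$, while $J_o$ is an extension of $E$ by $\GG_a$. A nonzero homomorphism $J_o\to\GG_a$ would give a nonconstant function on $E$ with at most a simple pole at $o$ and no other poles \cite[Chapters III and V]{Serre}. There is no such function, so all fibers of $J$ are linearly reductive.

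Let $\cX=B_EJ$. Its stabilizers are connected, so its normalized orbits are the stacks $\cX\times_E\Spec R$ given by the $R$-points of $E$. Each has exactly one limit. By Theorem B, $\cX$ has a proper good moduli space.

Now take $R=\cO_{E,o}$. The inclusion $\GG_m\to J_K$ gives $\Theta_K\to B\GG_{m,K}\to\cX$. Together with the trivial torsor over $R$, this defines $\Theta_R\setminus0\to\cX$. A filling over $R'$, restricted to $B\GG_{m,R'}$, would extend the inclusion to a homomorphism $\GG_{m,R'}\to J_{R'}$. This homomorphism would be trivial on the special fiber, since $J_o$ contains no nontrivial torus. The image of $-1$ would then be a nonzero section of the \'etale group scheme $J[2]$ which vanishes on the special fiber. This is impossible.
\end{example}

\subsection*{Failure of truncation}

\begin{example}\label{ex-complexes}
Let $\cX$ be the open substack of the stack of perfect complexes \cite{TV} whose points are the zero complex and $x=k[1]\oplus k$. It is a smooth Artin $2$-stack, with atlas $\bA^1\to\cX$ given by the complex $\cO\xrightarrow{\,t\,}\cO$. At $x$ we have $\pi_1=\GG_m^2$ and $\pi_2=\GG_a$, and at the open point both groups are trivial. The normalized orbits are $\cX_R$ and $(\cG_x)_R$. So Theorem B applies, and the good moduli space is a point.

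No $1$-stack is \'etale over $\cX$ at $x$, since $\pi_2$ has positive dimension. Moreover, the $1$-truncation of $\cX$ in the \'etale topology is not algebraic. If it were, the morphism to it from $\bA^1$ would be smooth by the infinitesimal criterion. But this morphism has fiber $\GG_m^2$ over $x$ and $\bA^1\setminus0$ over the open point, so its relative dimension is not constant.
\end{example}

\end{document}
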